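\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\ep}{\varepsilon}
\newcommand{\bR}{{\bf R}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bT}{{\bf T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\ta}{{\mathtt a}}
\newcommand{\tb}{{\mathtt b}}
\newcommand{\tc}{{\mathtt c}}
\newcommand{\td}{{\mathtt d}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dist}{dist}

\title[Positive exponents without physical measures]{Surface maps with
  positive Lyapunov exponents and no physical measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that Viana's conjecture fails in dimension two. Every closed
  surface carries a $C^\infty$ map, whose only singularities are folds
  and cusps, such that Lebesgue almost every orbit has two positive
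  Lyapunov exponents and slow approximation to the critical set, while
  time averages diverge almost everywhere and no invariant measure
  satisfies the Entropy Formula. The same construction gives surface
  maps with infinitely many ergodic absolutely continuous invariant
  measures whose exponents are bounded away from zero. It also gives
  a local diffeomorphism of the $2$-torus with two positive exponents
  and divergent time averages on a set of positive area.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $f$ be a smooth map of a closed Riemannian manifold $M$ and let
$m$ be the volume. An invariant probability measure $\mu$ is
\emph{physical} if the set of points $z$ for which
\begin{equation}\label{eq:empirical}
  \frac1n\sum_{j=0}^{n-1}\delta_{f^j(z)}
\end{equation}
converges to $\mu$ in the weak$^*$ topology has positive volume. This
set is the \emph{basin} of $\mu$. A basic problem is to decide whether
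exponential instability of typical orbits is enough to produce such a
measure. Viana \cite{Vi} conjectured that it is: \emph{a smooth map
with only non-zero Lyapunov exponents at Lebesgue almost every point
admits a physical measure.}

In low dimensions a positive exponent is known to suffice. For a
$C^\infty$ map of the interval or the circle, almost every point with
a positive exponent is in the basin of an absolutely continuous
invariant measure, by work of Keller \cite{Ke} and Delplanque
\cite{De}. For $C^\infty$ surface diffeomorphisms the corresponding
result is due to Burguet \cite{Bu}; see also \cite{BCS}, and \cite{BB}
for higher dimensions. On the other hand, the recent preprint \cite{N}
disproves the conjecture in the class of partially hyperbolic systems.
It also conjectures that there is no such example with a
two-dimensional centre-unstable bundle.

Here we treat non-invertible maps of surfaces. We show that the
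conjecture is false for them, even if both exponents are positive and
the critical set is of the simplest kind.

\subsection{The Entropy Formula}

For an invariant probability measure $\mu$ let $\chi^+(\mu)$ be the
integral of the sum of its positive Lyapunov exponents. Ruelle's
inequality \cite{Ru} says that $h_\mu(f)\le\chi^+(\mu)$, and $\mu$
satisfies the \emph{Entropy Formula} if
\begin{equation}\label{eq:formula}
  h_\mu(f)=\chi^+(\mu).
\end{equation}
If $f$ is $C^2$ and $\log|\det Df|$ is $\mu$-integrable, then
\eqref{eq:formula} is equivalent to the SRB property, that is, to
absolute continuity along unstable manifolds \cite{QZ}. This suggests
a way of finding physical measures, followed by Ara\'ujo \cite{Ar} and
by Cowieson and Young \cite{CY}: take a zero-noise limit and prove
\eqref{eq:formula} for it by semicontinuity of entropy. In our main
example no invariant measure at all satisfies \eqref{eq:formula}.

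\subsection{Maps with critical sets}

From now on $M$ is a closed surface. We consider maps whose
singularities are \emph{folds and cusps}, which by Whitney's theorem
\cite{Wh} form an open and dense set of $C^\infty$ maps. For such a
map $0$ is a regular value of $\det Df$ in every chart. Hence the
critical set $\cC$ is a finite union of disjoint smooth circles and
$|\det Df|$ is comparable to $\dist(\cdot,\cC)$. In particular the
non-flatness conditions of \cite{ABV} hold.

Put $\dist_\delta(z,\cC)=\dist(z,\cC)$ if this number is less than
$\delta$, and $\dist_\delta(z,\cC)=1$ otherwise. The orbit of $z$ has
\emph{slow approximation to $\cC$} if
\begin{equation}\label{eq:slow}
  \lim_{\delta\to0}\,\limsup_{n\to\infty}\frac1n\sum_{j=0}^{n-1}
  -\log\dist_\delta(f^j(z),\cC)=0.
\end{equation}
The starting point of \cite{Ar} is the following theorem, which we
quote for the maps at hand. See \cite{Pi} for extensions.

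\begin{theorem}[Alves, Bonatti and Viana \cite{ABV}]\label{thm:ABV}
  Suppose that \eqref{eq:slow} holds for almost every $z$, with the
  limit in $\delta$ uniform in $z$, and that for some $c>0$ and almost
  every $z$
  \begin{equation}\label{eq:NUE}
    \limsup_{n\to\infty}\frac1n\sum_{j=0}^{n-1}
    \log\|Df(f^j(z))^{-1}\|\le-c.
  \end{equation}
  Then $f$ has finitely many ergodic absolutely continuous invariant
  probability measures, and their basins cover almost all of $M$.
\end{theorem}

Condition \eqref{eq:NUE} implies that the Lyapunov exponents are at
least $c$. Our main result shows that it cannot be replaced by this
consequence.

\begin{theorem}\label{thm:main}
  Every closed surface $M$ admits a $C^\infty$ map $f:M\to M$, whose
  only singularities are folds and cusps, and a number $\lambda>0$,
  with the following properties.
  \begin{enumerate}
  \item For Lebesgue almost every $z$ and all $v\in T_zM\setminus\{0\}$,
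    \[
    \lim_{n\to\infty}\frac1n\log\|Df^n(z)v\|=\lambda.
    \]
  \item Condition \eqref{eq:slow} holds for almost every $z$, with the
    limit in $\delta$ uniform in $z$.
  \item For almost every $z$ the sequence \eqref{eq:empirical}
    diverges. So $f$ has no physical measure.
  \item Every invariant probability measure $\mu$ is singular and
    satisfies $h_\mu(f)<\chi^+(\mu)$.
  \end{enumerate}
\end{theorem}

By \cite{De} there is no such example in dimension one, and by
\cite{Bu} no $C^\infty$ surface diffeomorphism combines (3) with even
one positive exponent. The finiteness part of Theorem~\ref{thm:ABV}
fails as well under a hypothesis on the exponents alone.

\begin{theorem}\label{thm:infinite}
  Every closed surface admits a $C^\infty$ map, whose only
  singularities are folds and cusps, with infinitely many ergodic
  absolutely continuous invariant probability measures $\mu_r$ whose
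  Lyapunov exponents all converge to the same $\lambda>0$ as
  $r\to\infty$. Every weak$^*$ accumulation point of $(\mu_r)$ is
  singular.
\end{theorem}

\subsection{Local diffeomorphisms}

The behavior in items (1) and (3) of Theorem~\ref{thm:main} can occur
on a set of positive area without critical points.

\begin{theorem}\label{thm:local}
  There are a $C^\infty$ local diffeomorphism $f$ of $\bT^2$, a number
  $\lambda>0$ and a set $W$ of positive area such that, for every
  $z\in W$, the sequence \eqref{eq:empirical} diverges and
  $\frac1n\log\|Df^n(z)v\|\to\lambda$ for all $v\neq0$.
\end{theorem}

Thus the theorem of \cite{Bu}, that almost every point with a positive
exponent lies in the basin of an SRB measure, does not extend to local
diffeomorphisms. We do not control the orbits outside $W$. So we leave
open whether the map in Theorem~\ref{thm:main} can be a local
diffeomorphism, and we do not decide the conjecture of \cite{N}.

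\subsection{The mechanism}

A typical orbit of our map travels in a thin wandering rectangle. The
position of the rectangle encodes a finite word, and the position of
the point inside it is given by two coordinates $(\xi,\eta)$. The map
reads the word letter by letter. On a definite fraction of the letters
it applies a chaotic quadratic map to $\xi$. It rewrites the remaining
letters, and at the end of the word it exchanges $\xi$ and $\eta$. So
the two coordinates are expanded in turn, although the rectangles
shrink. The words grow so slowly that the time spent on one word is
negligible compared with the time already elapsed, and this makes the
exponents converge.

Coding a machine by a piecewise affine map of the plane is an idea of
Moore \cite{Mo}, and our rewriting rule is in the style of Post's tag
systems. Wandering domains with divergent time averages go back to
Colli and Vargas \cite{CV}; see also \cite{KS,BeB}. Those domains are
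contracted. Discontinuous piecewise expanding planar maps of finite
smoothness without absolutely continuous invariant measures were
found by Tsujii \cite{Ts} and Buzzi \cite{Bz}. The main work here is
to extend the machine to a smooth map of $M$ without creating any
other attractor. The extension has a flat tangency, which we control
by a bound period argument like the one for flat critical points in
\cite{BM}.

Section~\ref{sec:machines} states a general realization theorem for
machines, and Section~\ref{sec:proof} proves it. In
Section~\ref{sec:appl} we choose the machine and deduce
Theorems~\ref{thm:main}, \ref{thm:infinite} and \ref{thm:local}.

\section{Realization of machines by surface maps}
\label{sec:machines}

We write $|w|$ for the length of a word $w$ and $\ov w$ for its
reversal. Words may be empty. A \emph{machine} has a non-empty finite
alphabet $\cA$, an end marker $\#\notin\cA$, and a finite set of
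states, divided into \emph{modes} and \emph{copy states}. For some
pairs $(q,e)$, with $q$ a state and $e\in\cA\cup\{\#\}$, a next state
$q'$ is defined. These pairs are the \emph{transitions}, and each is
of one of four kinds:
\begin{itemize}
\item \emph{mix}: $q$ is a mode, $e\in\cA$ and $q'=q$;
\item \emph{open}: $q$ is a mode, $e\in\cA$ and $q'$ is a copy state;
\item \emph{write}: $q$ and $q'$ are copy states, $e\in\cA$, and a
  non-empty \emph{output} word $v$ over $\cA$ is specified;
\item \emph{swap}: $q$ is a copy state, $e=\#$ and $q'$ is a mode.
\end{itemize}

A \emph{configuration} is a pair $(q,w)$ of a mode and a word over
$\cA$. One configuration is designated as \emph{initial}. We call
$(q,w)$ \emph{legal} if, starting in $q$, the machine can read $w\#$
from left to right using transitions. It then ends in a mode $q'$. If
$v$ is the concatenation of the outputs, the \emph{successor} of
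$(q,w)$ is $(q',\ov v)$. We let $k(q,w)\ge1$ be the number of mix and
open transitions used. The successor of an illegal configuration is
by definition the initial one.

\subsection{The quadratic map}

Choose $a_0\in(1,2)$ such that $a_0-x^2$ is non-renormalizable and its
critical point is strictly preperiodic. A linear change of variable
turns it into a quadratic map $Q$, with critical point $0$, such that
$Q([-1,1])\subset(-1,1)$. By \cite{Mi} (see also
\cite[Chapter V]{MS}), $Q$ has a mixing invariant probability measure
$\nu$, equivalent to Lebesgue measure on $[Q^2(0),Q(0)]$, with
\[
\lambda_0=\int\log|Q'|\,d\nu\in(0,\infty).
\]
Every orbit in $[-1,1]$ enters $[Q^2(0),Q(0)]$. So the Birkhoff
averages of a $\nu$-integrable function converge to its integral
Lebesgue almost everywhere in $[-1,1]$.

Put $X=[-4,4]$ and $E=\{x:2\le|x|\le5/2\}$. Fix $C^\infty$ functions
$T$ and $G$, defined near $X$ and with non-degenerate critical points,
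such that
\[
T=G=Q\text{ on }[-1,1],\quad T=\mathrm{id}\text{ on }E,\quad
T(X)\subset\inte X,\quad G(X)\subset(-1,1).
\]

\subsection{The model}

Let $\alpha$ be the number of symbols in $\cA\cup\{\#\}$ and $\beta$
the number of states. Fix
\[
B\ge\max\{10\alpha,\ \sup_X|G'|\},\qquad K=20\alpha\beta,\qquad L=KB^3.
\]
For $e\in\cA\cup\{\#\}$ choose affine maps $\varphi_e$ of $\bR$, of
slope $1/B$, such that the intervals $\varphi_e(X)$ are pairwise
disjoint and contained in $(-1,1)$. For a word $u=u_1\dots u_\ell$ put
$\varphi_u=\varphi_{u_1}\circ\dots\circ\varphi_{u_\ell}$. Define the
$C^\infty$ function
\[
t(\eta)=0\ \text{ if }|\eta|\le2,\qquad
t(\eta)=20\exp\Big(-\frac1{L(|\eta|-2)}\Big)\ \text{ if }|\eta|>2.
\]
Then $0\le t<20$, $t(\pm3)>7$, and
\begin{equation}\label{eq:flat}
  |t'|=L\,t\,\log^2(20/t)\quad\text{where }t>0.
\end{equation}

Assign to the states $q$ the distinct heights
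$y_q\in\{0,40,\dots,40(\beta-1)\}$. We identify the rectangle
$N=X\times[-40,40\beta]$ with a subset of a chart of $M$, and use a
metric which is Euclidean near $N$. The \emph{tile} of a transition
$(q,e)$ is $X\times(y_q+\varphi_e([-3,3]))$. On it we prescribe
\begin{equation}\label{eq:rules}
  f\big(x,\,y_q+\varphi_e(\eta)\big)=
  \begin{cases}
    \big(T(x),\ y_{q'}+\eta\big)&\text{(mix)},\\
    \big(\varphi_\#(G(x)),\ y_{q'}+\eta\big)&\text{(open)},\\
    \big(\varphi_{\ov v}(x),\ y_{q'}+\eta\big)&\text{(write, with output }v),\\
    \big(\eta,\ y_{q'}+x+t(\eta)\big)&\text{(swap)}.
  \end{cases}
\end{equation}
The \emph{rectangle of a configuration} is
\[
R(q,w)=\big\{\big(\xi,\,y_q+\varphi_{w\#}(\eta)\big):\ \xi\in X,\ |\eta|\le2\big\},
\]
with coordinates $(\xi,\eta)$. Distinct configurations have disjoint
rectangles.

\begin{theorem}[Realization]\label{thm:real}
  For every machine and every closed surface $M$ there is a
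  $C^\infty$ map $f:M\to N\subset M$, whose only singularities are
  folds and cusps, which is given by \eqref{eq:rules} on the tiles and
  has the following properties.
  \begin{enumerate}
  \item Each rectangle $R(q,w)$ is mapped by a positive iterate of $f$
    into the rectangle of its successor. If $(q,w)$ is legal, this
    iterate is $f^{|w|+1}$, it uses only \eqref{eq:rules}, and in
    coordinates it is
    \[
    (\xi,\eta)\mapsto\big(\eta,\ G\circ T^{k-1}(\xi)\big),\qquad k=k(q,w).
    \]
  \item The set $\Lambda$ of points of $N$ whose forward orbits meet
    no rectangle $R(q,w)$ has zero area.
  \item Every invariant probability measure $\mu$ with
    $\mu(\Lambda)=1$ satisfies $h_\mu(f)<\chi^+(\mu)$.
  \end{enumerate}
\end{theorem}

The critical set of $f$ has zero area, so preimages of null sets are
null. We use this without further comment.

\section{Proof of the realization theorem}
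\label{sec:proof}

\subsection{Construction of the map}

Here we construct $f$ and prove item (1) of Theorem~\ref{thm:real}.

Let $R_0$ be the rectangle of the initial configuration. Let $H$ be
the compact set of points of $N$ whose second coordinate lies in none
of the intervals $y_q+\varphi_e((-4,4))$, where $(q,e)$ is a
transition. It contains
\[
H_0=\{(x,y)\in N:\ |y-y_q|>1\text{ for all }q\},
\]
which is a union of horizontal bands. The rest of $N$ is covered by
the tiles and their \emph{margins}
$X\times(y_q+\varphi_e(\pm[3,4]))$. Besides \eqref{eq:rules} we
arrange the following, where $f=(f_1,f_2)$.
\begin{itemize}
\item[(P1)] $f(H)\subset R_0$.
\item[(P2)] Each margin contains a \emph{steep strip} $X\times J$,
  with $J$ a closed interval, on which
  \[
  2<f_1<\tfrac52,\qquad|\partial_yf_2|>K,\qquad
  |\partial_xf_1|,\ |\partial_yf_1|,\ |\partial_xf_2|<\tfrac14.
  \]
  The rest of the margin is mapped into $H\cup R_0$.
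\end{itemize}

We first define a map $f_0$. It is given by \eqref{eq:rules} on the
tiles, and on $H$ it is the constant $(9/4,y^0)$, where $y^0$ is the
middle height of $R_0$. Consider a margin. On its common edge with the
tile, the second coordinate of \eqref{eq:rules} is constantly
$y_{q'}+3$, or constantly $y_{q'}-3$, or lies in $y_{q'}+(3,24)$. So
near this edge \eqref{eq:rules} takes values in a single band of
$H_0$. The band is convex. Using a cut-off function of $y$, we
interpolate inside it between \eqref{eq:rules} and a constant
$(9/4,y^1)$. On the remaining part of the margin we put
$f_0(x,y)=(9/4,\psi(y))$, where $\psi$ goes monotonically from $y^1$
to $y^0$ and is constant near both ends. We choose $\psi$ with
$|\psi'|>K$ on a closed interval $J$, and so close to $y^1$ or $y^0$
outside $\inte J$ that the image lies there in $H_0\cup\inte R_0$.

Now $f_0$ is smooth and $f_0(N)\subset\inte N$. Extend it to a
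slightly larger rectangle $N'$, still with values in $\inte N$, and
precompose with a smooth map $M\to N'$ which is the identity near $N$.
This defines $f_0$ on $M$. Near the union of the tiles its only
singularities are folds, which come from the critical points of $T$
and $G$. Having only folds and cusps is a jet transversality condition
\cite[Chapter VI]{GG}. By Thom's transversality theorem, applied with
perturbations which vanish on the tiles, there is a map $f$ with only
folds and cusps which equals $f_0$ on the tiles and is arbitrarily
$C^1$-close to $f_0$. The inequalities above are strict, and the
inclusions send compact sets into open sets. So $f$ satisfies (P1),
(P2) and $f(M)\subset N$.

Take a point of $R(q,w)$ with coordinates $(\xi,\eta)$. By
\eqref{eq:rules} its orbit visits the tiles of the transitions which
the machine uses while reading $w\#$. If the machine meets a pair
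which is not a transition, the orbit is in $H$ at that time and in
$R_0$ at the next. Otherwise, after $|w|$ iterates, it is in a swap
tile, with first coordinate $\varphi_{\ov v\#}(G\circ T^{k-1}(\xi))$,
where $v$ is the total output. Since $t(\eta)=0$, one more iterate
gives item (1).

\subsection{Orbits which avoid the rectangles}

By (P1), orbits in $\Lambda$ never meet $H$. By (P2), each point of
$\Lambda$ lies in a tile or in a steep strip. In particular it has a
\emph{state} $q$, defined by $|y-y_q|<1$. We speak of mix, open,
write, swap and steep \emph{steps} of the orbit, and call the first
three kinds \emph{reading steps}.

Let $Z=E\cup\varphi_\#([-1,1])$. A point $(x,y)\in\Lambda$ with state
$q$ is \emph{admissible} if
\begin{itemize}
\item $q$ is a mode and $x\in E$; or
\item $q$ is a copy state and $x=\varphi_u(\zeta)$ for some
  $\zeta\in Z$ and some word $u$ over $\cA$.
\end{itemize}
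In the first case we let $u$ be empty and $\zeta=x$. In the second
case $u$ and $\zeta$ are unique, because $Z$ is disjoint from
$\varphi_e(X)$ for $e\in\cA$. We call $(q,u)$ the \emph{type} of the
point, and write $\Lambda_0$ for the Borel set of admissible points.

Every open or steep step in $\Lambda$ leads to an admissible point,
with $u$ empty. Mix and write steps preserve admissibility and leave
$\zeta$ unchanged. The next lemma treats swap steps, and so shows that
$f(\Lambda_0)\subset\Lambda_0$.

\begin{lemma}\label{le:swap}
  Let $z=(\varphi_u(\zeta),\,y_q+\varphi_\#(\eta))\in\Lambda_0$ lie in
  a swap tile, with $u=u_1\dots u_\ell$. Then $\eta\in E$, and there
  is an integer $j$ with $0\le j\le\ell+1$ such that
  \begin{equation}\label{eq:depth}
    5B^{-j-1}\le t(\eta)<5B^{-j}.
  \end{equation}
  Let $p=\max\{j-2,0\}$. The $p$ steps following the swap are reading
  steps, with letters $u_1,\dots,u_p$. If $q''$ is the state of
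  $f^{p+1}(z)$, the second coordinate of this point is
  \begin{equation}\label{eq:after}
    y_{q''}+\varphi_{u_{p+1}\dots u_\ell}(\zeta)+B^p\,t(\eta).
  \end{equation}
\end{lemma}

\begin{proof}
  The second coordinate of $f(z)$ is $y_{q'}+\varphi_u(\zeta')$, where
  $\zeta'=\zeta+B^\ell t(\eta)$. Suppose that
  $t(\eta)\le B^{-\ell-1}$, so that $|\zeta'-\zeta|\le1/B$. If
  $\zeta\in\varphi_\#([-1,1])$, then $\zeta'\in\varphi_\#([-2,2])$ and
  $f(z)\in R(q',u)$. If $\zeta\in E$, then $1<|\zeta'|<3$. In this
  case the orbit of $f(z)$ either falls into $H$ while reading $u$, or
  reads all of $u$ and then lands in $H_0$. Each alternative
  contradicts $z\in\Lambda$. Hence $t(\eta)>B^{-\ell-1}$.

  We have $\varphi_u(\zeta)+t(\eta)\in[-4,24)$ and $f(z)\notin H_0$,
  so $t(\eta)<5$. This gives $2<|\eta|<2+1/L$, hence $\eta\in E$. It
  also gives \eqref{eq:depth} for some $j\ge0$, and $j\le\ell+1$
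  because $B>5$.

  Finally put $s_i=\varphi_{u_{i+1}\dots u_\ell}(\zeta)+B^it(\eta)$,
  so that $s_{i-1}=\varphi_{u_i}(s_i)$. For $1\le i\le p$ we have
  $i<\ell$ and $B^it(\eta)<1$, so $|s_i|<2$. The orbit avoids $H$, so
  by induction the $i$th step after the swap takes place in a tile
  with letter $u_i$, and leads to height $s_i$ relative to the new
  state.
\end{proof}

We cut the orbit of an admissible point into \emph{moves}. Each move
has a \emph{label} and a \emph{weight} $\omega\ge2$, as follows.
\begin{itemize}
\item If the point makes a reading step, this step is the move. The
  label is the letter and $\omega=B$.
\item If it makes a steep step, this step is the move. The label
  consists of the symbol $e$ and the sign of the margin, together with
  the state of the image. The weight is $\omega=K/2$.
\item If it makes a swap step, the move consists of this step and the
  next $p$ steps, as in Lemma~\ref{le:swap}. The label consists of $j$
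  and the sign of $\eta$. The weight is $\omega=K(j+1)^2$.
\end{itemize}
The type of the point and the label determine the duration of the move
and the type of its endpoint. By the choice of $B$ and $K$,
\begin{equation}\label{eq:kraft}
  \sum_{\text{labels}}\frac1\omega\le
  \frac\alpha B+\frac{4\alpha\beta}K+\frac2K\sum_{j\ge0}\frac1{(j+1)^2}
  \le\frac12.
\end{equation}

\begin{lemma}\label{le:cone}
  Let $z,\tilde z\in\Lambda_0$ have the same type, and let their first
  moves have the same label, of weight $\omega$. Put
  $\Delta=|y-\tilde y|$ and $\delta=|\zeta-\tilde\zeta|$, and let
  $\Delta',\delta'$ be the same quantities after the move. Then
  \begin{enumerate}
  \item $\delta'\le\max\{\delta,\Delta'\}$;
  \item if $\delta\le\Delta$, then $\Delta'\ge\omega\Delta$ and
    $\delta'\le\Delta'$.
  \end{enumerate}
  The same holds for tangent vectors at $z$, with $\Delta=|dy|$ and
  $\delta=|d\zeta|$.
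\end{lemma}

\begin{proof}
  The second inequality in (2) follows from the first one and (1).

  For a reading step, $\Delta'=B\Delta$ and $\delta'\le\delta$, since
  $\varphi_\#\circ G$ is $1$-Lipschitz.

  For a steep step we have $|x-\tilde x|\le\delta$, so (P2) gives
  \[
  \Delta'\ge K\Delta-\delta/4,\qquad\delta'\le(\delta+\Delta)/4.
  \]
  If $\Delta\le\delta$, then $\delta'\le\delta$. If $\delta\le\Delta$,
  then $\Delta'\ge K\Delta/2\ge\delta'$.

  For a swap move, $\zeta$ is first replaced by $\eta$ and then
  undergoes reading steps. So
  $\delta'\le|\eta-\tilde\eta|=B\Delta$. The label confines $\eta$ and
  $\tilde\eta$ to an interval on which, by \eqref{eq:flat} and
  \eqref{eq:depth},
  \[
  B^p|t'|\ge B^{j-2}\cdot L\cdot5B^{-j-1}\log^2(4B^j)\ge5K(j+1)^2=5\omega.
  \]
  Hence \eqref{eq:after} gives $\Delta'\ge5\omega B\Delta-\delta$. If
  $B\Delta\le\delta$, then $\delta'\le\delta$. If $\delta\le B\Delta$,
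  then $\Delta'\ge4\omega B\Delta\ge\delta'$.

  Only bounds on partial derivatives were used, so the argument
  applies to tangent vectors too.
\end{proof}

Applying Lemma~\ref{le:cone} to a vertical vector, we see that if the
first $k$ moves of $z\in\Lambda_0$ have weights
$\omega_1,\dots,\omega_k$ and total duration $\tau_k$, then
\begin{equation}\label{eq:growth}
  \|Df^{\tau_k}(z)\|\ge\omega_1\cdots\omega_k.
\end{equation}

\subsection{The area of $\Lambda$}

Here we prove item (2) of Theorem~\ref{thm:real}.

Fix $x\in X$ and a state $q$. The admissible points $(x,y)$ with state
$q$ all have the same type and the same $\zeta$. By
Lemma~\ref{le:cone}(2), two of them with the same first $k$ labels are
at distance at most $2/(\omega_1\cdots\omega_k)$. By \eqref{eq:kraft},
the set of all these points has outer length at most $2\cdot2^{-k}$
for every $k$. Fubini's theorem gives $m(\Lambda_0)=0$.

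An orbit in $\Lambda$ which never enters $\Lambda_0$ makes no open or
steep step. So it cannot leave a mode, and it makes at most one swap
step. From some time on it makes only reading steps. Its height
$y-y_q$ then belongs to each of the sets
\begin{equation}\label{eq:cantor}
  C_k=\bigcup_{u\in\cA^k}\varphi_u(X),
\end{equation}
whose length is at most $8(\alpha/B)^k$. Therefore $\Lambda$ is
contained in a countable union of preimages of null sets, and
$m(\Lambda)=0$.

\subsection{The entropy of measures on $\Lambda$}

Here we prove item (3) of Theorem~\ref{thm:real}. By the ergodic
decomposition we may assume that $\mu$ is ergodic. Let $\kappa$ be the
measure of the union of the swap tiles and the steep strips.

Suppose first that $\kappa=0$. Typical orbits cannot go from a copy
state to a mode. So either they make only write steps, or they make
only mix steps in one mode. In both cases $\log B$ is a Lyapunov
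exponent. In the first case the second coordinate is determined by the
initial state and the sequence of letters, and the first coordinate is
contracted. Hence $h_\mu(f)\le\log\alpha<\log B$. In the second case
$f$ is, on the support of $\mu$, the product of $T$ and a shift on
fewer than $\alpha$ symbols. If $\chi_T$ is the exponent of the first
marginal of $\mu$, Ruelle's inequality for $T$ gives
\[
h_\mu(f)\le\max\{\chi_T,0\}+\log\alpha<\max\{\chi_T,0\}+\log B=\chi^+(\mu).
\]

Now suppose that $\kappa>0$. Typical orbits make infinitely many swap
or steep steps, so they enter $\Lambda_0$. This set is forward
invariant, so $\mu(\Lambda_0)=1$. Let $\chi$ be the top exponent of
$\mu$. It is non-negative by \eqref{eq:growth}. We will show that
\begin{equation}\label{eq:gap}
  h_\mu(f)\le\chi-\tfrac\kappa2\log2,
\end{equation}
which completes the proof.

Fix $\gamma\in(0,1)$. Let $V_n(z,\rho)$ be the set of points whose
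first $n$ iterates stay within distance $\rho$ of those of $z$. The
Brin--Katok theorem \cite{BK} says that
$\liminf_n-\frac1n\log\mu(V_n(z,\rho))$ tends to $h_\mu(f)$ as
$\rho\to0$, for $\mu$-almost every $z$. So there are $\ep>0$ and a set
$A\subset\Lambda_0$ of positive measure such that
\begin{equation}\label{eq:BK}
  \mu\big(V_n(z,2B\ep)\big)\le e^{-n(h_\mu(f)-\gamma)}
\end{equation}
for all $z\in A$ and all $n$ larger than a constant. Shrinking $A$, we
may assume that its points have the same type and that their
coordinates $\zeta$ differ by at most $\ep$. Fix an integer $s\ge1$
with $2^{1-s}\le\ep$.

Let $k_n(z)$ be the number of moves completed by time $n$. Every swap
or steep step begins a move. By the Ergodic Theorem, the $i$th such
step occurs at time $i/\kappa+o(i)$. After shrinking $A$ again, we
therefore have, for all $z\in A$ and all $n$ larger than a constant,
with $k=k_n(z)$,
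\begin{equation}\label{eq:typical}
  k\ge\kappa n/2,\qquad\tau_{k-s}\ge(1-\gamma)n,\qquad
  \omega_1\cdots\omega_k\le e^{(\chi+\gamma)n}.
\end{equation}
The last inequality comes from \eqref{eq:growth}. By \eqref{eq:kraft},
the number of sequences of labels compatible with \eqref{eq:typical}
is at most
\begin{equation}\label{eq:count}
  \sum_{k\ge\kappa n/2}2^{-k}e^{(\chi+\gamma)n}
  \le2\cdot2^{-\kappa n/2}e^{(\chi+\gamma)n}.
\end{equation}

Take $z,\tilde z\in A$ with the same sequence of $k$ labels, and let
$\Delta_i,\delta_i$ be their differences after $i$ moves. We claim that
$\max\{\Delta_i,\delta_i\}\le\ep$ for $0\le i\le k-s$. If
$\delta_i\le\Delta_i$, then Lemma~\ref{le:cone}(2) gives
$\Delta_i\le2^{i-k}\Delta_k\le2^{1-s}\le\ep$. If $\delta_i>\Delta_i$,
then either $i=0$ and $\delta_0\le\ep$, or $\delta_i\le\delta_{i-1}$
by Lemma~\ref{le:cone}(1). The claim follows by induction.

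At the intermediate times of a swap move, say the $(i+1)$st move, the
first coordinates differ by at most $B\Delta_i$ and the second ones by
at most $\Delta_{i+1}$. Hence
$\tilde z\in V_{\lfloor(1-\gamma)n\rfloor}(z,2B\ep)$. So $A$ is
covered by sets of this form, centered in $A$, whose number is bounded
by \eqref{eq:count}. With \eqref{eq:BK} this yields
\[
(1-\gamma)(h_\mu(f)-\gamma)\le\chi+\gamma-\tfrac\kappa2\log2.
\]
Letting $\gamma\to0$ we obtain \eqref{eq:gap}. This proves
Theorem~\ref{thm:real}.

\section{Positive exponents and divergent averages}
\label{sec:appl}

\subsection{A machine with slowly growing words}
\label{sec:program}

Let $\cA=\{\ta,\td,\tb,\tc,*\}$. A \emph{side} is a word over
$\{\ta,\td,\tb,\tc\}$ which contains $\tc$ exactly once. Write a side
as $U=v\,g\,V$, where $v$ is a word over $\{\ta,\td\}$ and
$g=g(U)\in\{\tb,\tc\}$. Let $\sigma$ be the substitution which doubles
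$\ta$ and $\td$ and fixes $\tb$ and $\tc$. Put $o_\tb=\ta\td\tb$ and
$o_\tc=\ta\td\tb\tc$. Then
\[
\Phi(U)=\sigma(V)\,o_g
\]
is again a side. With $D_i=\ta^{2^i}\td^{2^i}\tb$, the \emph{standard
sides} are
\[
U_{r,j}=D_{r-1}\cdots D_{r-j}\ \tc\ D_{r-j-1}\cdots D_0,
\qquad r\ge1,\quad0\le j\le r.
\]
They have length $2^{r+1}+r-1$, and
\begin{equation}\label{eq:standard}
  \Phi(U_{r,j})=U_{r,j-1}\quad(j\ge1),\qquad\Phi(U_{r,0})=U_{r+1,r+1}.
\end{equation}

The modes of the machine are the pairs $q=(\iota,p)$, with
\emph{colour} $\iota\in\bZ/2\bZ$ and $p\in\{0,\tb,\tc\}$. The copy
states are the triples $(q,g,i)$, with $q$ a mode, $g\in\{\tb,\tc\}$
and $i\in\{0,1,2\}$. Their colour is that of $q$. The transitions are
the following.
\begin{itemize}
\item In the mode $q=(\iota,p)$ the letters $\ta$ and $\td$ are mix
  transitions. A letter $g\in\{\tb,\tc\}$ is an open transition if
  $p\in\{0,g\}$. It leads to $(q,\tb,0)$ if $g=\tb$ and to $(q,\tc,1)$
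  if $g=\tc$.
\item In $(q,g,0)$ and $(q,g,1)$ a letter $e\in\{\ta,\td,\tb\}$ has
  output $\sigma(e)$ and keeps the state.
\item In $(q,g,0)$ the letter $\tc$ has output $\tc$ and leads to
  $(q,g,1)$.
\item In $(q,g,1)$ the letter $*$ has output $o_g*$ and leads to
  $(q,g,2)$.
\item In $(q,g,2)$ a letter $e\in\{\ta,\td,\tb,\tc\}$ has output $e$
  and keeps the state. The marker $\#$ leads to the mode $(\iota,g)$
  if $p=0$, to $(\iota,0)$ if $p=\tb$, and to $(\iota+1,0)$ if $p=\tc$.
\end{itemize}
Thus $((\iota,p),w)$ is legal exactly when $w=U*\ov{U'}$, where $U$ is
a side, $U'$ does not contain $*$, and $p\in\{0,g(U)\}$. The word of
its successor is $U'*\ov{\Phi(U)}$. Put
\[
\Gamma(\iota,r,j)=\big((\iota,0),\ U_{r,j}*\ov{U_{r,j}}\big),
\]
and let $\Gamma(0,1,1)$ be the initial configuration.

A \emph{cycle} is the passage from a configuration with $p=0$ to its
second successor. The two configurations read during a cycle are both
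legal exactly when $U$ and $U'$ are sides with $g(U)=g(U')$. The cycle
then replaces $U*\ov{U'}$ by $\Phi(U)*\ov{\Phi(U')}$, and it changes
the colour at its end exactly when $g(U)=\tc$. By \eqref{eq:standard},
$r+1$ cycles lead from $\Gamma(\iota,r,r)$ through
$\Gamma(\iota,r,r-1),\dots,\Gamma(\iota,r,0)$ to
$\Gamma(\iota+1,r+1,r+1)$. We call these cycles \emph{epoch $r$}.

\begin{lemma}\label{le:stabilize}
  The iterated successors of every configuration include one of the
  form $\Gamma(\iota,r,r)$.
\end{lemma}

\begin{proof}
  This is clear if an illegal configuration occurs. Otherwise, from
  some point on, the cycles apply $\Phi$ to two sides $U$ and $U'$,
  and $g(\Phi^nU)=g(\Phi^nU')$ for all $n\ge0$.

  Every side becomes standard under iteration of $\Phi$. Indeed, each
  iterate with $g=\tb$ removes one letter $\tb$ from the left of
  $\tc$, so an iterate with $g=\tc$ occurs. After it the side is
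  $P\tc$, where $P$ ends with $\tb$. If $P$ contains $r$ letters
  $\tb$, then $r$ further iterates erase $P$ and leave
  $\tc D_{r-1}\cdots D_0=U_{r,0}$.

  So we may assume that $U$ and $U'$ are standard. The sequence
  $g(\Phi^nU_{r,j})$ begins with $\tb^j\tc\tb^{r+1}\tc$, and so
  determines $(r,j)$. Hence $U=U'$, and \eqref{eq:standard} finishes
  the proof.
\end{proof}

\subsection{Maps with critical sets}
\label{sec:critical}

Here we prove Theorem~\ref{thm:main}. Let $f$ be the map which
Theorem~\ref{thm:real} associates with the machine above.

Let $\mu$ be an invariant probability measure. By
Theorem~\ref{thm:real}(1) and Lemma~\ref{le:stabilize}, each $R(q,w)$
is mapped by iterates of $f$ into infinitely many pairwise disjoint
rectangles. Each of these has measure at least $\mu(R(q,w))$, so
$\mu(R(q,w))=0$. Hence $\mu(\Lambda)=1$, and item (4) of
Theorem~\ref{thm:main} follows from Theorem~\ref{thm:real}(2) and (3).

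By Theorem~\ref{thm:real}(2) and Lemma~\ref{le:stabilize}, almost
every orbit avoids $\cC$ and reaches the rectangle of some
$\Gamma(\iota,r_0,r_0)$. Waiting for one more epoch, we may assume
that its coordinates there satisfy $(\xi,\eta)\in[-1,1]^2$. So it is
enough to prove items (1)--(3) for almost every point $z$ of this
kind. We take $\xi$ and $\eta$ Birkhoff typical for $Q$ and $\nu$,
with respect to $\log|Q'|$ and to the functions
$\mathbf 1_{\{|x|<\delta\}}\log|x|$ with $\delta$ rational.

\subsubsection{Time count}

A cycle starting at $\Gamma(\iota,r,j)$ with $j\ge1$ lasts
$2^{r+3}+4r$ iterates of $f$, and applies $Q^{2^r+1}$ to each of the
two coordinates. The cycle with $j=0$ lasts $O(2^r)$ iterates and
applies $Q$ to each coordinate. So epoch $r$ has duration
\begin{equation}\label{eq:epoch}
  N_r=r\,2^{r+3}(1+o(1)).
\end{equation}
If time $n$ belongs to epoch $r>r_0$, then $n\ge N_{r-1}$, and
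therefore
\begin{equation}\label{eq:small}
  2^r=o(n).
\end{equation}
Let $n_1$ and $n_2$ be the numbers of times that $Q$ has been applied
to $\xi$ and to $\eta$ by time $n$. It follows that $n_1/n\to1/8$ and
$n_2/n\to1/8$.

\subsubsection{Lyapunov exponents}

By \eqref{eq:rules}, the matrix $Df^n(z)$ is diagonal or antidiagonal,
with non-zero entries
\[
B^{i_1}(Q^{n_1})'(\xi)\qquad\text{and}\qquad B^{i_2}(Q^{n_2})'(\eta).
\]
The powers of $B$ come only from the affine coordinates of the initial
rectangle and from the words stored in $f^n(z)$. These words have
length $O(2^r)$. So $i_1,i_2=o(n)$ by \eqref{eq:small}, and both
entries have modulus $\exp(n\lambda_0/8+o(n))$. This proves item (1)
with $\lambda=\lambda_0/8$.

\subsubsection{Slow approximation}

The orbit of $z$ stays in the union of the compact sets
$[-1,1]\times(y_q+\varphi_e([-1,1]))$, which lie in the interiors of
the tiles. Near these sets, $\cC$ consists of the line $x=0$ in the
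mix and open tiles. At the times when the orbit is in such a tile, its
first coordinate runs through the $Q$-orbits of $\xi$ and $\eta$. So
for small rational $\delta$
\[
\lim_{n\to\infty}\frac1n\sum_{j=0}^{n-1}-\log\dist_\delta(f^j(z),\cC)
=\frac14\int_{|x|<\delta}-\log|x|\,d\nu(x).
\]
The right side does not depend on $z$ and tends to $0$ with $\delta$.
The sums on the left are monotone in $\delta$, so item (2) follows.

\subsubsection{Divergence of time averages}

Let $\phi:M\to\bR$ be continuous, equal to $1$ on the tiles of states
of colour $0$, and equal to $0$ on the other tiles. Along the orbit of
$z$ the function $\phi$ is constant during each epoch, and its value
alternates from one epoch to the next. By \eqref{eq:epoch},
\[
\frac{N_r+N_{r-2}+N_{r-4}+\cdots}{N_r+N_{r-1}+N_{r-2}+\cdots}
\longrightarrow\frac23.
\]
So the time averages of $\phi$ accumulate on both $1/3$ and $2/3$.
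This proves item (3) and completes the proof of
Theorem~\ref{thm:main}.

\subsubsection{Infinitely many absolutely continuous measures}

Here we prove Theorem~\ref{thm:infinite}. Add to the machine the
transitions which, in the states $(q,\tb,0)$, read $*$, have output
$o_\tb*$ and lead to $(q,\tb,2)$. Let $f$ be given by
Theorem~\ref{thm:real} for the new machine.

Put $P_r=D_{r-1}\cdots D_0$. The configuration
$((0,0),P_r*\ov{P_r})$ is now legal, as is its successor, and it is
its own second successor. The cycle lasts $p_r=2^{r+3}+4r-4$ iterates.
On the part $(\xi,\eta)\in[-1,1]^2$ of its rectangle,
\[
f^{p_r}=Q^{2^r+1}\times Q^{2^r+1}.
\]
Since $\nu$ is mixing, $\nu\times\nu$ is ergodic for this map. So
$\mu_r=\frac1{p_r}\sum_{i=0}^{p_r-1}f^i_*(\nu\times\nu)$ is an ergodic
absolutely continuous invariant probability measure. Both its
exponents equal $(2^r+1)\lambda_0/p_r$, which tends to $\lambda_0/8$.

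Until $*$ is read, the unread word has length at least $|P_r|$.
Afterwards the output has length at least $|P_r|$. So for each $k$ and
all large $r$, the measure $\mu_r$ is supported in the compact set
\[
\{(x,y)\in N:\ x\in C_k\ \text{ or }\ y-y_q\in C_k\text{ for some }q\},
\]
with $C_k$ as in \eqref{eq:cantor}. The area of this set tends to $0$
as $k\to\infty$. Hence every accumulation point of $(\mu_r)$ is
singular. In particular infinitely many of the $\mu_r$ are distinct.
This proves Theorem~\ref{thm:infinite}.

\subsection{Local diffeomorphisms}

Here we prove Theorem~\ref{thm:local}. We use the machine of
Subsection~\ref{sec:program}, and the same $\varphi_e$ and $y_q$, on
the torus $(\bR/40\bZ)\times(\bR/40\beta\bZ)$. The quadratic map is
replaced by two circle coverings. The first expands, and the second
brings most points back to $[-1,1]$.

Let $S$ be an odd $C^\infty$ covering of $\bR/40\bZ$ of degree $4$
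such that $S(x)=x/2$ on $[-1,1]$, $0<S(x)<x$ on $(0,2]$, $S'\ge1/2$
everywhere, and $S'\ge4.2$ outside $[-2,2]$. The points which stay
outside $[-2,2]$ for $i$ iterates form a set of length at most
$40(4/4.2)^i$. Points of $[-2,2]$ enter $[-1,1]$ in bounded time and
remain there. So for some $C>0$ and $\theta<1$
\begin{equation}\label{eq:capture}
  \mathrm{Leb}\{x:S^i(x)\notin[-1,1]\}\le C\theta^i,\qquad i\ge0.
\end{equation}

For each transition $(q,e)$ and $|\eta|\le3$ put
\[
F\big(x,\,y_q+\varphi_e(\eta)\big)=\big(F_{q,e}(x),\ y_{q'}+\eta\big),
\]
where $F_{q,e}$ is an orientation preserving covering of degree $4$,
chosen as follows. For a mix transition it is $x\mapsto4x$ if $e=\ta$,
and $S$ if $e=\td$. For an open, write or swap transition, its
restriction to $X$ is $\varphi_\#$, $\varphi_{\ov v}$ or the identity,
respectively. The second component of $F$ extends to a covering of the
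$y$-circle, since we may insert full turns between the given
intervals. The first component extends by convex interpolation of
lifts. So $F$ extends to a skew product which is a local
diffeomorphism of the torus.

Let $\Psi$ be a diffeomorphism which, in the coordinates $(x,\eta)$ of
each swap tile, is the rotation $(x,\eta)\mapsto(-\eta,x)$ on the disc
of radius $2$, and which is the identity outside the discs of radius
$5/2$. We take $f=F\circ\Psi$.

Start in the rectangle of $\Gamma(0,r_0,r_0)$, with
$(\xi,\eta)\in[-1,1]^2$. A cycle of epoch $r$ with $j\ge1$ applies to
each coordinate, up to sign, the odd map $x\mapsto S^s(4^sx)$ with
$s=2^{r-1}$, provided that the results lie in $[-1,1]$. The cycle with
$j=0$ only changes signs. So let $s_0\le s_1\le\cdots$ be the sequence
in which $2^{r-1}$ is repeated $r$ times for each $r\ge r_0$, and
define on the circle
\[
\xi_0=\xi,\qquad\xi_{k+1}=S^{s_k}(4^{s_k}\xi_k).
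\]
Call $\xi\in[-1,1]$ \emph{good} if
$S^{\lceil\sqrt{s_k}\rceil}(4^{s_k}\xi_k)\in[-1,1]$ for every $k\ge0$.

\begin{lemma}
  If $r_0$ is large, the good points form a set of positive length.
\end{lemma}

\begin{proof}
  Let $\xi$ be uniformly distributed in $[-1,1]$, and let $v_k$ be the
  total variation of the density of $4^{s_k}\xi_k$. Push forward a
  probability density of variation $v$. Under $x\mapsto4x$ the new
  variation is at most $v/4$. Under $S$ it is at most $2v+C_1$, where
  $C_1=\sup|(1/S')'|$. Hence $v_0\le1$ and
  \[
  v_{k+1}\le4^{-s_{k+1}}2^{s_k}(v_k+C_1)\le(v_k+C_1)/2.
  \]
  So these densities are bounded independently of $k$ and $r_0$. By
  \eqref{eq:capture}, the probability that $\xi$ is not good is at
  most a constant times $\sum_{r\ge r_0}r\,\theta^{2^{(r-1)/2}}$. This
  is less than $1$ for large $r_0$.
\end{proof}

Let $W$ be the set of points of the rectangle for which $\xi$ and
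$\eta$ are both good. It has positive area. The orbit of each $z\in W$
follows the machine forever, so \eqref{eq:epoch} and \eqref{eq:small}
hold, and the time averages diverge as in
Subsection~\ref{sec:critical}. For good $\xi$,
\[
\log\frac{d\xi_{k+1}}{d\xi_k}=s_k\log4-s_k\log2+O(\sqrt{s_k}).
\]
So in the coordinates of the rectangles, a cycle of epoch $r$ with
$j\ge1$ has diagonal derivative, and both entries have modulus
$\exp((1+o(1))2^{r-1}\log2)$. Its duration is $(1+o(1))2^{r+3}$. At
time $n$, the changes of coordinates and the unfinished cycle
contribute factors $\exp(O(2^r))=\exp(o(n))$. Therefore
$\frac1n\log\|Df^n(z)v\|\to(\log2)/16$ for every $v\ne0$. This proves
Theorem~\ref{thm:local}.

\end{document}
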